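\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{mainthm}{Main Theorem}

\title{A short proof of the undecidability of $\mathbb Q^{(2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define $\mathbb N$ in the compositum $\mathbb Q^{(2)}$ of all quadratic fields, and so prove that this field is undecidable, using no number theory deeper than the Hasse--Minkowski theorem.
\end{abstract}
\maketitle

\section{Introduction}

This note concerns one case of a problem that goes back to A. Tarski and J. Robinson.

\begin{problem}
Given an algebraic extension of $\mathbb Q$ of infinite degree, determine whether its first-order theory is decidable.
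\end{problem}

The case of $\mathbb Q^{(2)}$, the compositum of all quadratic fields, was settled by C. Mart\'inez-Ranero, J. Utreras and C. Videla \cite{MUV}. Their proof has three steps. The ring of integers is definable by a theorem of Videla \cite{V}. A definable set of totally real integers is then built from units, by means of Hasse's theorem on the unit index and Hilbert's solution of Waring's problem. Finally, the four square theorem and a finiteness theorem of J. Robinson \cite{JR62} provide the finite sets required by the undecidability criterion of Robinson and C. W. Henson \cite{VD}.

C. Springer \cite{Sp1,Sp2} extended this argument to other fields, and in \cite{Sp2} he shortened the second step while keeping the other two. B. Mazur, K. Rubin and A. Shlapentokh \cite{MRS1} found a different proof, which covers every $K^{(d)}$, the compositum of the extensions of degree at most $d$ of a number field $K$. They define $\mathbb Z$ in the ring of integers by congruences between units, using the rank of the unit group, and they quote Shlapentokh's generalisation \cite{Sh} of Videla's theorem to reach the field.

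We prove the following without any of these results.

\begin{mainthm}
The set $\mathbb N$ is first-order definable in $\mathbb Q^{(2)}$ without parameters. Consequently $\mathbb Q^{(2)}$ interprets R. Robinson's theory $Q$, and $\mathrm{Th}(\mathbb Q^{(2)})$ is undecidable.
\end{mainthm}

The statement is known from \cite{MUV,MRS1}; our contribution is the proof. Its new point is Lemma \ref{finite}, which says that two divisibility conditions single out $\{-n,\dots,n\}$ among \emph{all} totally real algebraic integers. This removes the need for a finiteness theorem and for the Robinson--Henson criterion. We have not found it in the literature. It also proves J. Robinson's conjecture that the ring of integers of every totally real field is undecidable (see \cite[Remark 2.13]{MRS1}). The abelian case was obtained recently in \cite{MRS2}, from a theorem on houses of cyclotomic integers.

The other ideas are borrowed. Lemma \ref{integral} is a weak form of Videla's theorem, which we prove directly by J. Robinson's method of quadratic forms and inductive sets \cite{JR49,JR59}; compare K. Fukuzaki \cite{F}. Lemma \ref{real} is a variant of Springer's use of units congruent to $1$ modulo $3$ \cite[\S\S2--3]{Sp2}. Describing a finite set through the divisors of a product, and passing from finite sets to $\mathbb N$, are devices of J. Robinson \cite{JR59,JR62}. Playing divisibility against the size of conjugates is familiar from the work of J. Denef \cite{D}. For the background of the problem, see the survey of J. Koenigsmann \cite{K}.

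\section{Undecidability}

We write $L=\mathbb Q^{(2)}\subset\mathbb C$, and $\mathcal O_L$ for its ring of algebraic integers. \emph{Definable} means first-order definable in the language of rings without parameters, and $0\in\mathbb N$. Since $L/\mathbb Q$ is abelian, complex conjugation commutes with every automorphism of $L$. In particular, the real elements of $L$ are totally real. As the norm of an algebraic integer lies in $\mathbb Z$,
\begin{equation}\label{small}
\text{an algebraic integer whose conjugates all have modulus less than $1$ is $0$.}\tag{$*$}
\end{equation}

Let $v$ be a valuation of $L$ above a prime $p$, and let $F_v$ denote the completion at $v$ of a subfield $F$. The group $\mathbb Q_p^\times$ has at most eight square classes, each containing a rational number. Hence $[L_v:\mathbb Q_p]\le 8$, and $L_v$ is generated over $\mathbb Q_p$ by the square roots of finitely many rational numbers that depend only on $p$. We normalise $v$ by $v(L^\times)=\mathbb Z$, so that $v(4)\le16$.

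We quote only the following textbook facts \cite[\S63 and 66:1]{OM}. They concern the form
\[
q_e=e\,y_0^2-a\,y_1^2-b\,y_2^2+ab\,y_3^2,
\]
whose determinant is $e$ times a square. A form is \emph{isotropic} if it has a nontrivial zero.

\begin{thm}\label{forms}
Let $k$ be a finite extension of $\mathbb Q_p$ with valuation $v$, and let $a,b,e\in k^\times$.
\begin{enumerate}[\rm(i)]
\item If $t\in k$ and $v(t)>v(4)$, then $1+t$ is a square in $k$.
\item The form $q_e$ is isotropic over $k$ if $e$ is not a square, and also if $2,a,b$ are units.
\item For suitable $a,b\in k^\times$, the form $q_1$ is anisotropic over $k$.
\end{enumerate}
Moreover (Hasse--Minkowski), a nondegenerate quadratic form over a number field is isotropic if it is isotropic over every completion.
\end{thm}

The first lemma takes the place of the definability of $\mathcal O_L$.

\begin{lemma}\label{integral}
There is a definable subset $A$ of $L$ with $\mathbb Z\subseteq A\subseteq\mathcal O_L$.
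\end{lemma}

\begin{proof}
For $a,b,\pi\in L$ put $e(x)=\pi+\pi^2x^{18}$ and
\[
X(a,b,\pi)=\{x\in L\colon q_{e(x)}\text{ is isotropic over }L\}.
\]
Let $A$ be the intersection of those sets $X(a,b,\pi)$ that contain $0$ and are closed under $x\mapsto x\pm1$. Then $A$ is definable and contains $\mathbb Z$. Given a valuation $v_0$, it suffices to find such a set on which $v_0\ge0$.

Choose $a,b$ such that $q_1$ is anisotropic over $L_{v_0}$. We may take $a,b\in L^\times$, since square classes are open by (i). Let $P$ be a finite set of primes, including the one below $v_0$, outside which $2,a,b$ are units. Let $F\subset L$ be a number field that contains $a,b,\sqrt{-1}$ and satisfies $F_v=L_v$ for every $v$ above $P$. By the Chinese remainder theorem in $F$, there is $\pi\in F$ with $v(\pi)=1$ for all these $v$. We claim that
\[
X(a,b,\pi)=\{x\in L\colon v(x)\ge0\text{ for all }v\in\Delta\},
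\]
where $\Delta$ is the set of those $v$ above $P$ for which $q_1$ is anisotropic over $L_v$. The right side is a ring and $v_0\in\Delta$, so this will finish the proof.

Let $x\in L$ and let $v$ lie above $P$. If $v(x)\ge0$, then $v(e(x))=1$, so $e(x)$ is not a square in $L_v$, and $q_{e(x)}$ is isotropic over $L_v$ by (ii). If $v(x)<0$, then
\[
e(x)=(\pi x^9)^2(1+\pi^{-1}x^{-18})
\]
is a nonzero square in $L_v$ by (i), because $v(\pi^{-1}x^{-18})\ge17$. In this case $q_{e(x)}$ is equivalent to $q_1$ over $L_v$. Thus $q_{e(x)}$ is anisotropic over $F(x)_v=L_v$ exactly when $v\in\Delta$ and $v(x)<0$. It is isotropic over every other completion of the number field $F(x)$, by (ii) at the finite places and because there are no real places. The claim follows from the Hasse--Minkowski theorem over $F(x)$.
\end{proof}

\begin{lemma}\label{real}
The definable set
\[
W=\{w\in A\colon z^2=w(1+3z)\text{ for some }z\in L\}
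\]
contains $\mathbb Z$ and consists of totally real algebraic integers.
\end{lemma}

\begin{proof}
Quadratic equations over $\mathbb Q$ are solvable in $L$, so $\mathbb Z\subseteq W$. Let $w\in W$, with witness $z$. Then $z\in\mathcal O_L$, and $u=1+3z$ is a unit, since $u(1+9w-3z)=1$. Hence
\[
\frac{z-\bar z}{u}=\frac13\Bigl(1-\frac{\bar u}{u}\Bigr)
\]
is an algebraic integer. The conjugates of $\bar u/u$ have modulus $1$, so those of this integer have modulus at most $2/3$. By \eqref{small}, $z$ is real, and therefore so is $w=z^2/u$.
\end{proof}

For $m,g,h\in L$ consider the set
\[
S(m,g,h)=\{y\in W\colon m\in(1+y^2)W\text{ and }h\in(g+y^2)W\}.
\]

\begin{lemma}\label{finite}
For each $n\in\mathbb N$ there are positive integers $m,g,h$ with $S(m,g,h)=\{-n,\dots,n\}$.
\end{lemma}

\begin{proof}
Take
\[
m=\prod_{k=0}^n(1+k^2),\qquad g=2m^{n+2},\qquad h=\prod_{k=0}^n(g+k^2).
\]
Since $\mathbb Z\subseteq W$, the set $S(m,g,h)$ contains $-n,\dots,n$. Conversely, let $y\in S(m,g,h)$ and put
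\[
\alpha=\Bigl(\frac{m}{1+y^2}\Bigr)^{n+1}\cdot\frac{\prod_{k=0}^n(k^2-y^2)}{g+y^2}.
\]
Both fractions are algebraic integers; for the second, note that its numerator is congruent to $h$ modulo $g+y^2$ in $\mathbb Z[y]$. Every conjugate $t$ of $y$ is real, so
\[
|k^2-t^2|\le(1+k^2)(1+t^2)\qquad\text{and}\qquad g+t^2\ge g.
\]
Hence every conjugate of $\alpha$ has modulus at most $m^{n+2}/g=1/2$. By \eqref{small}, $\alpha=0$, that is, $y=\pm k$ for some $k\le n$.
\end{proof}

These intervals are all that is needed to define the natural numbers.

\begin{mainthm}
The set $\mathbb N$ is definable in $L$. Consequently $L$ interprets $Q$, and $\mathrm{Th}(L)$ is undecidable.
\end{mainthm}

\begin{proof}
Writing $S$ for $S(m,g,h)$, let $\nu(x)$ be the formula
\[
\exists m,g,h\ \bigl[\,m\ne0\ \wedge\ 0\in S\ \wedge\ \forall y\,\bigl((y\in S\wedge y\ne x)\rightarrow y+1\in S\bigr)\bigr].
\]
Every $n\in\mathbb N$ satisfies $\nu$, by Lemma \ref{finite}. If some $x\notin\mathbb N$ satisfied $\nu$, induction would give $\mathbb N\subseteq S$. Then $m/(1+k^2)$ would be a nonzero algebraic integer for every $k\in\mathbb N$, which contradicts \eqref{small} for large $k$. So $\nu$ defines $\mathbb N$.

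Restricting quantifiers to $\nu$ interprets in $L$ the standard model of arithmetic, which is a model of $Q$ and has undecidable theory.
\end{proof}

The last two proofs use only that $W$ is a definable set of totally real algebraic integers containing $\mathbb Z$. They therefore apply in any ring $R$ of totally real algebraic integers, with $W=R$. Thus a single formula defines $\mathbb N$ in all such rings, which proves the conjecture of J. Robinson mentioned in the introduction.

\end{document}
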